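\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title[Geodesic flows without padding]{From skew Anosov flows to geodesic flows, without padding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barthelm\'e, Salmoiraghi and Tsang proved that bicontact padding surgery followed by Goodman surgery takes any skew Anosov flow with orientable foliations to a finite cover of a geodesic flow. We give a short proof, which shows that the padding step can be left out. We encode Anosov flows by rotating families of 1-forms on a punctured surface, and use Dehn twists in flat cylinders to produce the rotation that padding would insert. Combined with results of Asaoka--Bonatti--Marty and of Tsang, this yields the Christy--Fried--Ghys conjecture.
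\end{abstract}

\maketitle

\section{Introduction}

Goodman \cite{Goo83} and Fried \cite{Fri83} showed how to perform Dehn surgery on a closed orbit of a 3-dimensional Anosov flow so that the result is again Anosov. The main problem about this operation is whether it connects all the flows that it could.

\begin{conj}[Christy, Fried, Ghys]\label{conj}
Goodman surgeries take any transitive Anosov flow with orientable foliations to a suspension.
\end{conj}

Three results are directly relevant here.
\begin{itemize}
\item Asaoka--Bonatti--Marty \cite{ABM24} reduced the conjecture to \textbf{skew} flows, those whose bifoliated orbit space is a diagonal strip.
\item Tsang \cite{Tsa24b,Tsa26} proved it for flows on graph manifolds, including finite covers of geodesic flows.
\item Barthelm\'e--Salmoiraghi--Tsang \cite[Theorem 1.2]{BST26} passed from a skew flow to a finite cover of a geodesic flow by a new operation, bicontact padding surgery, followed by Goodman surgery.
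\end{itemize}
We prove the last theorem in the following stronger form, in which the padding step is empty.

\begin{thm}\label{thm:main}
Let $\phi$ be a skew Anosov flow with orientable foliations. Finitely many Goodman surgeries take $\phi$ to a finite cover of the geodesic flow of a hyperbolic orbifold with at most one cone point.
\end{thm}

\begin{cor}\label{cor:main}
Conjecture \ref{conj} holds.
\end{cor}

The corollary relies on the preprints \cite{Tsa24b,Tsa26}. The theorem does not, and neither statement uses a result of \cite{BST26}.

\subsection{Outline of proof}

We describe flows by \emph{positive loops}: families $\eta_t$ of 1-forms on the pages of an open book whose kernels rotate monotonically with $t$. The flow is tangent to the kernels of $\eta_t$ and of a form $dt+\epsilon\beta$. We ask that $\eta_t$ be \emph{closed} for an interval of times. On that interval, hyperbolicity only requires $d\beta$ to be positive on the pages. Consequently any closed leaf of such an $\eta_t$ can be made a closed orbit, and composing the monodromy with a Dehn twist along it is a Goodman surgery.

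A Birkhoff section with one boundary component gives a positive loop for $\phi$. We modify it in three steps.
\begin{enumerate}
\item Twisting along the cylinders of a square-tiled surface makes $\eta_t$ complete any desired number of full turns. This complicates the monodromy.
\item Given enough turns, we can twist along curves of winding number zero. The boundary twist is a product of such twists \cite{CS23}, and inserting it adds turns while keeping the monodromy. So a fixed number of turns yields arbitrarily many.
\item We use these turns to make the monodromy trivial. The manifold is then Seifert fibered, and the Ghys--Barbot theorem identifies the flow.
\end{enumerate}

\subsection{Relation with earlier work}

Step (3), including its use of \cite{Mar25}, \cite{CS23} and \cite{Bar96}, is the strategy of \cite{BST26}. That paper also suggests, in its Section 7.2, that positive twists and a factorization of the boundary twist might imitate padding. The obstacle noted there is that padding seemed necessary to realize the twists. Closed forms and step (1) remove that obstacle.

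We thereby avoid the padding construction and its slope analysis, the standardization of boundary orbits, and convex surface theory. We also do not need Marty's theorem that skew flows are Reeb flows, the existence of strongly adapted contact forms, or the transfer of a Birkhoff section to a Reeb flow. We use the results of Fried and Shannon on Birkhoff sections instead.

Several ingredients are borrowed. Forms like $dt+\epsilon\beta$ are due to Thurston--Winkelnkemper \cite{TW75}. Dehn twists along straight curves were related to Goodman surgery by Dehornoy--Shannon \cite{DS19} and Tsang \cite{Tsa24a}. The local model in Proposition \ref{prop:twist} is a version of Salmoiraghi's surgery \cite{Sal25}. Making a path positive by superposing fast rotation is a standard device in contact geometry, as in \cite{EP00}.

\subsection*{Conventions}

Anosov flows live on closed 3-manifolds, have orientable foliations, and are considered up to orbit equivalence. By structural stability, a smooth path of Anosov flows is constant in this sense. We write $*$ for concatenation of paths.

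\section{Preliminaries}

\subsection{A criterion for Anosov flows}

Fix a volume form $\Omega$ on a closed 3-manifold $M$, and write $\gamma\wedge d\gamma'=[\gamma,\gamma']\,\Omega$ for 1-forms $\gamma,\gamma'$. The \textbf{flow of a pair} $(\theta,\eta)$ of pointwise independent 1-forms is generated by the vector field $X$ with $\iota_X\Omega=\eta\wedge\theta$. Set
\[
A=[\theta,\theta],\qquad B=-[\eta,\eta],\qquad a=-[\eta,\theta],\qquad b=[\theta,\eta].
\]
Contracting with $X$ gives $\mathcal L_X\theta=a\theta+A\eta$ and $\mathcal L_X\eta=B\theta+b\eta$.

\begin{lemma}\label{lem:criterion}
Suppose that $A>0$, that $B\ge0$, and that for some $T$ every orbit segment of length $T$ meets $\{B>0\}$. Then $X$ is Anosov with orientable foliations, provided that either
\begin{enumerate}[label=(\roman*)]
\item $(a+b)^2<4AB$, or
\item some smooth $\rho\ge0$ satisfies $2|a|\le\rho B$ and $|X\rho+(a+b)\rho|<2A$.
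\end{enumerate}
\end{lemma}

Case (i) is the Liouville pair criterion \cite{Hoz20,Mas22}. Case (ii) with $\rho=0$ is Hozoori's strongly adapted condition \cite{Hoz25}.

\begin{proof}
In the coordinates $(p,q)=(\theta,\eta)$ on $TM/\langle X\rangle$, the linearized flow is $\dot p=ap+Aq$, $\dot q=Bp+bq$. Its time $T$ map sends the cone $pq\ge0$ strictly inside itself. By the cone criterion there is a continuous invariant splitting $E^u\oplus E^s$, with $pq>0$ on $E^u$ and $pq<0$ on $E^s$.

We find a function $L$, comparable to the squared norm on each summand, with $\dot L>0$ on $E^u$ and $\dot L<0$ on $E^s$. In case (i) take $L=|pq|$, since the derivative $Bp^2+(a+b)pq+Aq^2$ of $pq$ is positive. In case (ii) take $L=p^2+\rho|pq|$. With upper signs on $E^u$ and lower signs on $E^s$,
\[
\pm\dot L=(\rho B\pm2a)p^2+\bigl(2A\pm(X\rho+(a+b)\rho)\bigr)|pq|+\rho Aq^2>0.
\]
By compactness, the flow on $TM/\langle X\rangle$ is uniformly hyperbolic, so $X$ is Anosov \cite{Doe87}. The sign of $p$ orients both bundles.
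\end{proof}

\subsection{Goodman surgery and Birkhoff sections}

To perform \textbf{Goodman surgery} on a closed orbit $c$, take a thin transverse annulus, parallel and close to $c$, in one of the four quadrants around $c$. Cut along it and reglue by a monotone power of a Dehn twist, with the sign that reinforces hyperbolicity. The resulting surgery slopes are those meeting the \textbf{degeneracy slope}, the framing given by the stable leaf of $c$, exactly once.

A \textbf{Birkhoff section} is a compact immersed surface bounded by closed orbits, with embedded transverse interior, that meets every orbit in bounded time.

\begin{thm}[Fried, Shannon]\label{thm:FS}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item On a transitive Anosov flow, Goodman surgery on $c$ is orbit equivalent to Fried's surgery of the same slope, which leaves the flow on $M\setminus c$ unchanged \cite{Sha20}.
\item The return map of a Birkhoff section of an Anosov flow is pseudo-Anosov, and its invariant foliations are the traces of the weak foliations. In particular the flow is transitive \cite{Fri83}.
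\item The flow is determined by the mapping class of the return map, together with the meridian and degeneracy slope at each boundary orbit \cite[Theorem B]{Sha21}.
\end{enumerate}
\end{thm}

Let $\sim$ be the equivalence relation generated by Goodman surgery. By (a), surgery on a transitive flow preserves transitivity and can be undone by another surgery. Surgery also preserves nontransitivity, because the transverse boundary of a proper trapping region misses $c$. Hence, if $\phi$ is transitive and $\phi\sim\phi'$, then finitely many Goodman surgeries take $\phi$ to $\phi'$.

\begin{thm}\label{thm:sections}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item A skew Anosov flow has an embedded Birkhoff section with one boundary component \cite[Theorem F]{Mar25}.
\item An Anosov flow having a Birkhoff section with one boundary component, embedded or not, is skew \cite[Corollary C]{ABM24}.
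\end{enumerate}
\end{thm}

\begin{thm}[Ghys \cite{Ghy84}, Barbot \cite{Bar96}]\label{thm:GB}
An Anosov flow on a Seifert fibered space is orbit equivalent to a fiberwise finite cover of the geodesic flow of a hyperbolic metric on the base orbifold.
\end{thm}

\section{Positive loops}\label{sec:loops}

\subsection{Definition}

Let $S$ be an oriented once-punctured surface of genus $g\ge1$, and put $m=2g-1$. Identify a neighborhood of the puncture with the $m$-fold cover of a disc in $\R^2$ punctured at the origin. A 1-form on $S$ is \textbf{standard} if it has constant coefficients near the puncture. An orientation-preserving diffeomorphism is \textbf{standard} if it covers a linear map near the puncture. In compact families, these neighborhoods are understood to be uniform.

A path $\eta_t$ of standard forms is \textbf{positive} if $\eta_t\wedge\dot\eta_t>0$. This is an open condition. The segment from $\eta$ to $\eta'$ is positive exactly when $\eta\wedge\eta'>0$.

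Suppose $(\eta_t)_{t\in\R}$ is positive and $\eta_{t+1}=F^*\eta_t$ for a standard diffeomorphism $F$. Then $\eta_t$ and $\dot\eta_t$ define 1-forms $\eta$ and $\nu$ on the mapping torus
\[
N=S\times\R\,/\,(p,t+1)\sim(F(p),t),
\]
whose fibers we call \textbf{pages}. Near the puncture, $\eta_t$ and $\dot\eta_t$ are the differentials of linear functions. These descend to functions $u,v$ on the end of $N$, where
\[
\eta=du-v\,dt.
\]
Write $u+iv=re^{i\psi}$. The map $(u,v,t)$ is an $m$-fold covering from the end of $N$ onto the product of a punctured disc with $\R/\Z$.

\begin{defn}\label{def:loop}
Such a pair $\Gamma=(F,\eta_t)$ is a \textbf{positive loop} with \textbf{monodromy} $F$ if
\begin{enumerate}
\item $\eta_t$ is closed for all $t$ in some open interval, and
\item the end of $N$ contains a closed curve along which $(\Delta\psi,\Delta t)=(2\pi,1)$.
\end{enumerate}
A time is \textbf{flat} if it lies in an interval as in (1). A \textbf{homotopy} is a smooth family of positive loops that, locally in the parameter, share such an interval. The monodromy may vary in a homotopy.
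\end{defn}

The fundamental group of the end is generated by the curve in (2) and the curve in a page with $(\Delta\psi,\Delta t)=(2\pi m,0)$. So $u$, $v$ and $z=t-\psi/2\pi\in\R/m\Z$ are coordinates on the end. Adding the \textbf{binding} $\{u=v=0\}$ gives a closed manifold $M(\Gamma)$, a Dehn filling of $N$. It carries the volume form $\Omega=dt\wedge\eta\wedge\nu$, which equals $dz\wedge du\wedge dv$ near the binding.

\begin{rmk}
A loop is determined by $F$ and the path $(\eta_t)_{t\in[0,1]}$. We allow this path to have corners, with positivity holding for both one-sided derivatives. Such a loop or homotopy stands for its convolution in $t$ with a narrow bump function. Convolution preserves positivity, standardness and equivariance, and it only slightly shrinks the intervals in (1). Condition (2) persists under deformation by continuity.
\end{rmk}

\subsection{The flow of a positive loop}

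\begin{constr}\label{constr}
Take a tube $U=\{r\le r_0\}$ around the binding with $2\pi r_0^2<1$, and let $0<r_1<r_0$. Choose smooth functions as follows:
\begin{itemize}
\item $\chi=\chi(r)$ is nondecreasing, vanishes for $r\le r_1$, and equals $1$ near $r_0$;
\item $k=k(r^2)$ is convex in $r^2$, has $k(0)=1/2\pi$, and vanishes for $r\ge r_1$.
\end{itemize}
Extend them by $\chi=1$ and $k=0$ outside $U$. Define smooth 1-forms on $M(\Gamma)$ by
\[
\widehat\eta=du-\chi v\,dt,\qquad \theta_0=dt-k\,d\psi
\]
on $U$, and by $\widehat\eta=\eta$, $\theta_0=dt$ elsewhere. Then $d\theta_0=K\,du\wedge dv$ with $K=-2k'(r^2)$, and convexity gives
\begin{equation}\label{eq:K}
0\le k\le K,\qquad r^2K\le 1/\pi.
\end{equation}
A smooth 1-form $\beta$ on $M(\Gamma)$ is \textbf{adapted} if
\begin{enumerate}[label=(\alph*)]
\item $[\theta_0,\beta]>0$, and
\item on the support of $[\widehat\eta,\beta]$, we have $\chi>0$ and $t$ is flat.
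\end{enumerate}
For adapted $\beta$ and small $\epsilon>0$, let $\phi(\Gamma)$ be the flow of the pair $(\theta_0+\epsilon\beta,\widehat\eta)$.
\end{constr}

\begin{lemma}\label{lem:beta}
Adapted forms exist, and they form a convex set.
\end{lemma}

\begin{proof}
Convexity is clear. On $U$, put $\beta_U=dz+r^2d\psi+\bigl(\int_0^r2s\chi(s)\,ds\bigr)dt$. Then $d\beta_U=2r\,dr\wedge(d\psi+\chi\,dt)$ and $[\theta_0,\beta_U]=2$. In the coordinates $(r,\psi,t)$, the field $R=\partial_t-\chi\partial_\psi$ is tangent to $\partial U$ and lies in the kernels of $\widehat\eta$ and $d\beta_U$. Extend it over $N$ with $dt(R)=1$ and $\widehat\eta(R)=0$.

Let $J=[t_1,t_2]$ be a short interval of flat times. On the page $t=t_1$, the form $\beta_U$ restricts to $(r^2-1/2\pi)d\psi$. This has positive integral over the boundary of the part of the page outside $U$. So it extends to a form $\beta_0$ on the page with $d\beta_0>0$.

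Pull $\beta_0$ back to $S\times[t_1,t_2+1]$ by projecting along $R$. Over $U$, the difference between this pullback and $\beta_U$ is closed and restricts to zero on the first page, so it is exact. After adding an exact form supported near $U$, the pullback equals $\beta_U$ over $U$. Now glue the two ends of the slab over $J$ by a partition of unity in $t$. The resulting form $\beta$ satisfies (a). It has $\iota_Rd\beta=0$, hence $\widehat\eta\wedge d\beta=0$, on $U$ and for $t\notin J$. This gives (b).
\end{proof}

\begin{prop}\label{prop:flow}
The flow $\phi(\Gamma)$ is Anosov, and it depends only on the homotopy class of $\Gamma$.
\end{prop}

\begin{proof}
We check Lemma \ref{lem:criterion}(ii). All constants below are independent of $\epsilon$. We have
\[
A=K\bigl(1+\epsilon\beta(\partial_z)\bigr)+\epsilon[\theta_0,\beta]+O(\epsilon^2)\ge c(K+\epsilon)
\]
for some $c>0$. Outside $U$ we have $B=1$, and on $U$ we have $B=\partial_v(\chi v)\ge\chi$. On $\{\chi=0\}$ we have $dv(X)=-1+O(\epsilon)$, so orbits leave this set in bounded time.

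Since $\widehat\eta=du$ wherever $K\ne0$, we have $a=-\epsilon[\widehat\eta,\beta]$. At flat times $\theta_0\wedge d\widehat\eta=0$, so $b=O(\epsilon)$ there.

Choose a product of cutoff functions $\rho_0=\lambda(t)\zeta(r)$ that equals $1$ on the support of $a$. Here $\lambda$ is supported in flat times, while $\zeta$ vanishes near the binding and equals $1$ outside a compact subset of $\{K>0\}$. By (b), $B$ is bounded below on the support of $a$. So $\rho=C\epsilon\rho_0$ satisfies $2|a|\le\rho B$ for a suitable $C$.

From $dt(X)=k\,d\psi(X)-\epsilon\beta(X)$ and \eqref{eq:K} we get $X\rho_0=O(K+\epsilon)$. Therefore
\[
|X\rho+(a+b)\rho|=O\bigl(\epsilon(K+\epsilon)\bigr)<2A
\]
for all small $\epsilon$, and the flow is Anosov.

Any two choices of $(\chi,k)$ are joined by a path: first shrink the support of $k$, then interpolate $\chi$. The construction in Lemma \ref{lem:beta} can be done smoothly along such a path, or locally along a homotopy of $\Gamma$. The choices of $\beta$ are convex, and one $\epsilon$ serves for a compact family. Structural stability finishes the proof.
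\end{proof}

We write $\Gamma\sim\Gamma'$ when $\phi(\Gamma)\sim\phi(\Gamma')$.

\subsection{Twisting along a closed leaf}

Let $t_0\in(0,1)$ be a flat time of $\Gamma$, and let $c$ be a closed leaf of $\ker\eta_{t_0}$. Since $\eta_{t_0}$ is closed, $c$ lies in an annulus of closed leaves. By Poincar\'e--Hopf, $c$ is nonseparating. Let $\tau$ be a power of a Dehn twist in this annulus that preserves each leaf, so that $\tau^*\eta_{t_0}=\eta_{t_0}$. Replacing $\eta_t$ by $\tau^*\eta_t$ for $t_0\le t\le1$ gives the \textbf{twisted loop} $\Gamma^\tau$, with monodromy $F\tau$.

\begin{prop}\label{prop:twist}
$\Gamma^\tau\sim\Gamma$.
\end{prop}

\begin{proof}
\emph{Normal form.} Shift time so that $t_0=0$, and let $\nu_0$ be the right derivative there. We may assume that $\eta_t=\eta_0+t\nu_0$ near $0$. Indeed, replace short arcs on either side of $\eta_0$ by their chords, and then insert the vertices $\eta_0\pm\delta\nu_0$ for much smaller $\delta$. This is a homotopy fixing $\eta_0$, so it also induces a homotopy of $\Gamma^\tau$.

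The closed forms $\eta_0,\nu_0$ give coordinates $(x,y)$ near $c=\{y=0\}$, with $x$ periodic, in which $\eta_t=dy-t\,dx$. We can choose an adapted $\beta$ equal to $-y\,dx$ near $c\times\{0\}$. To do so in Lemma \ref{lem:beta}, put $J$ slightly before $0$, and take $R=\partial_t$ and $\beta_0=-y\,dx$ near $c$. The extension $\beta_0$ still exists because $c$ is nonseparating.

Fix $\delta>0$ so that these formulas hold on the box $|y|\le\delta$, $|t|\le3\delta$. After a leaf-preserving isotopy, $\tau(x,y)=(x+G(y),y)$, where $G$ is monotone and $G'$ is supported in $(-\delta,\delta)$. Since $\Gamma$ is obtained from $\Gamma^\tau$ by twisting with $\tau^{-1}$, it suffices to treat the case $G'\ge0$.

\emph{The twisted flow.} Let $\kappa(t)$ be nondecreasing, with $\kappa=0$ for $t\le\delta$ and $\kappa=1$ for $t\ge2\delta$. On the box, set
\[
\sigma=dx+\kappa(t)G'(y)\,dy,\qquad \eta'_t=dy-t\sigma,\qquad \beta'=-y\sigma.
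\]
These forms agree with $\eta,\beta$ near the bottom and sides of the box, and with $\tau^*\eta,\tau^*\beta$ near the top. Extend them accordingly. We have
\[
\eta'_t\wedge\dot\eta'_t=(1+t^2\dot\kappa G')\,dx\wedge dy>0.
\]
This remains true as $\kappa|_{t\ge0}$ moves linearly to the constant $1$, so the new loop is homotopic to $\Gamma^\tau$. The form $\beta'$ is adapted to it, because $d\beta'$ restricts to $dx\wedge dy$ on pages and the box lies in flat times.

On the box, the old and new flows both satisfy $\dot y=t$ and $\dot t=\epsilon y$. The old one has $\dot x=1$, so $c\times\{0\}$ is a closed orbit. The new one has $\dot x=1-\kappa G'\dot y$. For small $\epsilon$, the two flows are identified, by the identity or by $\tau$, outside the union of the orbit segments
\[
t=\sqrt{h^2+\epsilon y^2},\qquad |y|\le\delta,\qquad \delta/2\le h\le2\delta.
\]
Along such a segment, the new flow displaces $x$ by the additional amount
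\[
D(h)=-\int\kappa\bigl(\sqrt{h^2+\epsilon y^2}\bigr)G'(y)\,dy,
\]
which decreases from $0$ to $-\int G'$. So the new flow is conjugate to the old one cut along the transverse annulus $\{y=0,\ \delta/2\le t\le2\delta\}$ and reglued by the monotone twist $(x,t)\mapsto(x+D(t),t)$.

\emph{This is a Goodman surgery.} On this annulus, the coordinates of Lemma \ref{lem:criterion} are $p=dt$ and $q=-t\,dx$. The regluing acts by $(p,q)\mapsto(p,q-tD'p)$, with $-tD'\ge0$. This preserves the cone $pq\ge0$, does not decrease $L$ on $E^u$, and does not increase $L$ on $E^s$. So the twist has Goodman's sign, and the proof of Lemma \ref{lem:criterion} shows that every such regluing along $\{y=0,\ 0<t\le2\delta\}$ is Anosov. By structural stability, we may take the annulus as thin and as close to $c\times\{0\}$ as we like.
\end{proof}

\section{Modifying the monodromy}

A \textbf{coframe} is a pair $e=(e_1,e_2)$ of standard 1-forms with $e_1\wedge e_2>0$. For a piecewise smooth path of coframes $P=(e^s)_{s\in[0,1]}$, its \textbf{coil} is the path of 1-forms
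\[
C_n(P)\colon s\longmapsto\cos(2\pi ns)\,e^s_1+\sin(2\pi ns)\,e^s_2 .
\]
Its wedge with its derivative is $2\pi n\,e_1^s\wedge e_2^s+O(1)$. So coils are positive for large $n$, uniformly over compact families. In particular, for large $n$, homotopic paths have coils that are homotopic through positive paths, and
\begin{equation}\label{eq:concat}
C_n(P*Q)\simeq C_{\lfloor n/2\rfloor}(P)*C_{\lceil n/2\rceil}(Q).
\end{equation}

In this section we fix a coframe $\omega$ of closed forms with rational periods. It makes $S$ a square-tiled surface punctured at its only cone point. Let $V$ be the plane spanned by $\omega_1,\omega_2$. A positive loop \textbf{contains $n$ turns} if its path is $\gamma*C_n(\omega)*\gamma'$, where $\omega$ denotes the constant path and $\gamma$ contains a flat time. Our goal is the following.

\begin{prop}\label{prop:reduce}
Suppose $g\ge5$. If a positive loop has a subarc in $V$, then it is equivalent to a positive loop whose monodromy is isotopic to the identity of $S$.
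\end{prop}

\subsection{Gaining turns}

\begin{lemma}\label{lem:gain}
For every $n$, a positive loop with a subarc in $V$ is equivalent to one containing $n$ turns.
\end{lemma}

\begin{proof}
A positive arc in $V$ turns monotonically about the origin. Choose an interior point $w$ of the arc that has rational slope and lies within angle $\pi/4$ of the end of the arc. Choose $w'\in V$ with $w\wedge w'>0$.

The foliation $\ker w$ decomposes $S$ into cylinders with commensurable moduli. As in \cite{Thu88}, for arbitrarily large $\ell$ there is thus an affine diffeomorphism $H$ with
\[
H^*w=w,\qquad H^*w'=w'-\ell w,
\]
which is a power of a Dehn twist on each cylinder. Deform the linear shear on each cylinder, by linear interpolation, to one supported in its interior. This is an isotopy through standard diffeomorphisms preserving $w$. By Propositions \ref{prop:flow} and \ref{prop:twist}, we may therefore apply $H^*$ to the part of the loop after $w$.

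The arc stays in $V$. As $\ell\to\infty$, the angle from $w$ to its end tends to $\pi$, so its total angle grows by at least $\pi/2$. Repeat until the total angle exceeds $2\pi(n+1)$. A homotopy in $V$ then makes the arc contain $C_n(\omega)$ in its interior.
\end{proof}

\subsection{Twisting along winding number zero curves}

Let $\mathcal G$ be the group of compactly supported diffeomorphisms $h$ of $S$ that preserve winding numbers of curves with respect to $\omega$. Since $H^1_c(S;\Z)\to H^1(S;\Z)$ is an isomorphism, this is equivalent to asking that $\omega$ be joined to $h^*\omega$ by a \textbf{based} path, meaning a path of coframes equal to $\omega$ near the puncture.

\begin{thm}[{Calderon--Salter \cite[Theorem B and Proposition 2.15]{CS23}}]\label{thm:CS}
Suppose $g\ge5$. Up to compactly supported isotopy, $\mathcal G$ is generated by the Dehn twists along nonseparating curves of winding number zero, and it acts transitively on these curves.
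\end{thm}

\begin{defn}
Let $h$ be a standard diffeomorphism and $P$ a path of coframes from $\omega$ to $h^*\omega$. The pair $(h,P)$ is \textbf{realizable} if there is an $n_0$ such that, for every $n\ge n_0$ and every positive loop containing $n$ turns,
\[
\bigl(F,\ \gamma*C_n(\omega)*\gamma'\bigr)\sim\bigl(Fh,\ \gamma*C_n(P)*h^*\gamma'\bigr).
\]
\end{defn}

It is essential that $n_0$ does not depend on the loop. Realizability is preserved when $(h,P)$ is deformed, by Proposition \ref{prop:flow}. It is also preserved under products: if $(h,P)$ and $(h',P')$ are realizable, then so is $(h'h,\,P*h^*P')$. To see this, split the turns into two halves, realize $(h',P')$ on the second and then $(h,P)$ on the first, and apply \eqref{eq:concat}.

\begin{lemma}\label{lem:realize}
Suppose $g\ge5$. For each $h\in\mathcal G$ there is a based path $P$ such that $(h,P)$ is realizable.
\end{lemma}

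\begin{proof}
By Theorem \ref{thm:CS} and the preceding remarks, it suffices to treat a power of a Dehn twist along a nonseparating curve $c$ of winding number zero. Some $j\in\mathcal G$ takes $c$ to a closed leaf of $\ker\omega_1$. Then $\omega'=j^*\omega$ is a coframe of closed forms, and $c$ is a closed leaf of $\ker\omega'_1$. Represent the twist by a leaf-preserving map $\tau$.

Let $Q$ be a based path from $\omega$ to $\omega'$ that is constant near its end, and let $\overline Q$ be its reverse. For large $n$, write $n'=\lfloor n/2\rfloor$ and $n''=\lceil n/2\rceil$. By \eqref{eq:concat},
\[
C_n(\omega)\simeq C_{n'}(Q)*C_{n''}(\overline Q).
\]
The junction is a flat time, at which the form is $\omega'_1$. Proposition \ref{prop:twist} lets us twist there, obtaining $C_{n'}(Q)*C_{n''}(\tau^*\overline Q)$.

Let $E$ be the segment from $\omega'$ to $\tau^*\omega'$. Its first component is constant, so the paths $C_{n'}(Q*E|_{[0,s]})$ all have the same endpoints. Hence $C_{n'}(Q)\simeq C_{n'}(Q*E)$ for large $n$. By \eqref{eq:concat}, the pair $(\tau,\,Q*E*\tau^*\overline Q)$ is realizable.
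\end{proof}

The next lemma takes the place of padding.

\begin{lemma}\label{lem:more}
Suppose $g\ge5$. There is an $n_0$ such that, for $n\ge n_0$, every positive loop containing $n$ turns is equivalent to one with the same monodromy containing $n+m$ turns.
\end{lemma}

\begin{proof}
Let $h$ be a Dehn twist, of either sign, along a small curve around the puncture. It lies in $\mathcal G$, so $(h,P)$ is realizable for some based $P$. Undo $h$ by rotating the end of $S$ through its cone angle $2\pi m$. This is an isotopy $h_s$ through standard diffeomorphisms. Appending $h_s^*\omega$ to $P$ gives a realizable pair $(\mathrm{id},P')$, where the closed path $P'$ makes $\pm m$ full rotations near the puncture. Choose the sign of $h$ to get $+m$.

Comparing with $\omega$, we may regard $P'$ as a loop of maps $S\to\mathrm{GL}_2^+(\R)$. Retract to $\mathrm{SO}(2)$ and lift the angle to $\R$. The total change of angle is $2\pi m$ everywhere, since $S$ is connected. Linear interpolation then deforms $P'$ to the uniform rotation of $\omega$ through $2\pi m$. The coil $C_n$ of that rotation is $C_{n+m}(\omega)$.
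\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduce}]
Let $n_0$ be as in Lemma \ref{lem:more}. By Lemma \ref{lem:gain}, we may assume that the loop contains $n_0$ turns. Let $F$ be its monodromy. The forms $\eta_t$ are nowhere zero and join $\omega_1$ to $F^*\omega_1$, so $F$ preserves winding numbers. Hence $F^{-1}$ is isotopic to some $h\in\mathcal G$.

By Lemma \ref{lem:more}, we can make the number of turns arbitrarily large while keeping $F$ fixed. Once it is large enough, Lemma \ref{lem:realize} replaces $F$ by $Fh$.
\end{proof}

\section{Application to skew Anosov flows}

\subsection{Birkhoff sections of large genus}

\begin{lemma}\label{lem:genus}
Every skew Anosov flow is equivalent under $\sim$ to one having an embedded Birkhoff section with one boundary component and genus at least $5$.
\end{lemma}

\begin{proof}
Take a section of some genus $g$ from Theorem \ref{thm:sections}(a). By Poincar\'e--Hopf, its stable foliation has $2(2g-1)$ prongs at the boundary. So the degeneracy slope is $\pm(2g-1)$ in the framing given by the section, and we may perform Goodman surgery of slope $\pm2g$ on the boundary orbit. This orbit is null-homologous, so the surgery adds a summand $\Z/2g$ to $H_1(M;\Z)$. The section survives with one boundary component, of multiplicity $2g$. The new flow is therefore skew by Theorem \ref{thm:sections}(b).

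Do this nine times, choosing a new embedded section each time. Then $H_1(M;\Z/2)$ has rank at least $9$. An embedded section with one boundary component is a page of an open book, so its first homology surjects onto that of $M$. The section given by Theorem \ref{thm:sections}(a) now has genus at least $5$.
\end{proof}

\subsection{The positive loop of a Birkhoff section}

Let $S$ be the interior of an embedded Birkhoff section of $\phi$ with one boundary component. By Theorem \ref{thm:FS}(b), the return map $f$ is pseudo-Anosov, preserves orientations of its foliations, and has no singularity in $S$. So $S$ has a translation structure $(dx,dy)$, of cone angle $2\pi m$ at the puncture, with $f^*dx=e^\mu dx$ and $f^*dy=e^{-\mu}dy$ for some $\mu>0$. Set
\[
\eta_t=e^{\mu t}dx+e^{-\mu t}dy,
\]
and orient $S$ by $\eta_t\wedge\dot\eta_t$.

The four half-leaves of the boundary orbit correspond to the four rays $v=\pm\mu u$. The meridian meets each of them once, and it meets each page once. So it has $(\Delta\psi,\Delta t)=(\pm2\pi,1)$. Replacing $y$ by $-y$ exchanges $u$ and $v/\mu$, so we may assume that the sign is $+$. Then $\Gamma_\phi=(f,\eta_t)$ is a positive loop, and $M(\Gamma_\phi)$ is the original manifold.

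\begin{prop}\label{prop:identify}
The flows $\phi(\Gamma_\phi)$ and $\phi$ are orbit equivalent.
\end{prop}

\begin{proof}
We use the notation of Construction \ref{constr}. Since $\ddot\eta_t=\mu^2\eta_t$, we have $\nu=dv-\mu^2u\,dt$ on $U$. Define
\[
\eta^\sharp=du-v\theta_0,\qquad \nu^\sharp=dv-\mu^2u\theta_0
\]
on $U$, and extend these by $\eta,\nu$. Then $\Omega=\theta_0\wedge\eta^\sharp\wedge\nu^\sharp$, and
\[
d\eta^\sharp=\theta_0\wedge\nu^\sharp-v\,d\theta_0,\qquad
d\nu^\sharp=\mu^2(\theta_0\wedge\eta^\sharp-u\,d\theta_0).
\]
For $\gamma_s=s\theta_0+(1-s)\nu^\sharp$ with $s\in[0,1]$, it follows that
\[
[\gamma_s,\gamma_s]=(1-s)^2\mu^2+K\gamma_s(\partial_z)^2,\qquad
[\eta^\sharp,\eta^\sharp]=-1+Kv^2,\qquad
[\gamma_s,\eta^\sharp]=[\eta^\sharp,\gamma_s].
\]
Consider the pairs
\[
\bigl(\gamma_s+s\epsilon\beta,\ \ \eta^\sharp-s\epsilon(1-\chi)v\beta\bigr).
\]
For small $\epsilon$ they have $a+b=O(\epsilon)$, and $B\ge1/2$ by \eqref{eq:K}. The function $[\gamma_s,\gamma_s]$ vanishes only where $s=1$ and $K=0$. There the coefficient of $\epsilon$ in $A$ is $[\theta_0,\beta]>0$. By compactness, $A\ge c\epsilon$ for some $c>0$, uniformly in $s$. So all these pairs define Anosov flows by Lemma \ref{lem:criterion}(i).

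At $s=1$, the second form is $\widehat\eta-(1-\chi)v(\theta_0+\epsilon\beta)$, so the flow is $\phi(\Gamma_\phi)$. At $s=0$, its generator $Y$ is the suspension field outside $U$. On $U$ it satisfies $\theta_0(Y)=1$, $\dot u=v$ and $\dot v=\mu^2u$. Thus the binding is a closed orbit, with half-leaves $v=\pm\mu u$, and away from it
\[
dt(Y)=1+k\,\frac{\mu^2u^2-v^2}{r^2}\ge1-\frac1{2\pi}>0.
\]
So a page is a Birkhoff section of $Y$ with the same monodromy, meridian and degeneracy slope as the given section of $\phi$. Theorem \ref{thm:FS}(c) finishes the proof.
\end{proof}

\subsection{Proof of main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:genus} and Proposition \ref{prop:identify}, we may assume that $\phi=\phi(\Gamma_\phi)$ with $g\ge5$.

Add small compactly supported closed forms to $dx$ and $dy$ so that their periods become rational. In positive order, the resulting forms make a coframe $\omega$ spanning a plane $V$. Make the same perturbation in the formula for $\eta_t$, multiplied by a cutoff in $t$ that is supported in $(0,1)$ and equals $1$ on $[1/3,2/3]$. Since positivity is open, this gives a homotopic loop with a subarc in $V$. By Proposition \ref{prop:reduce}, $\phi\sim\phi(\Gamma)$ for a loop $\Gamma$ whose monodromy is isotopic to the identity.

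Thus $M(\Gamma)$ is a Dehn filling of $S\times S^1$. The filling slope is not the $S^1$ factor, since that filling is reducible and carries no Anosov flow. So $M(\Gamma)$ is Seifert fibered with at most one singular fiber, and Theorem \ref{thm:GB} applies. Since $\phi$ is transitive, finitely many Goodman surgeries take it to $\phi(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By \cite[Corollary B]{ABM24}, Goodman surgeries take a transitive Anosov flow to a suspension or a skew flow. In the second case, Theorem \ref{thm:main} gives a transitive flow on a Seifert fibered space. By \cite[Theorem 1.2]{Tsa26} and \cite[Theorem 1.4]{Tsa24b}, Goodman surgeries take any transitive Anosov flow with orientable foliations on a graph manifold to a suspension.
\end{proof}

\section{Discussion and further questions}

The proof gives no useful bound on the number of surgeries. That number depends on the square-tiled approximation and on the factorizations provided by Theorem \ref{thm:CS}.

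\begin{quest}
Can the number of closed orbits used in Theorem \ref{thm:main} be bounded independently of the flow?
\end{quest}

\end{document}
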